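\documentclass{amsart}
\usepackage{fullpage,amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{question}{Question}

\def\BZ{\mathbb Z}
\def\BR{\mathbb R}
\def\BC{\mathbb C}
\def\calB{\mathcal B}
\def\calE{\mathcal E}
\def\calI{\mathcal I}
\def\tX{\widetilde X}
\def\Lhat{\hat\Lambda}
\def\la{\langle}
\def\ra{\rangle}
\def\a{\alpha}
\def\pt{\partial}
\def\per{\operatorname{per}}
\def\dist{\operatorname{dist}}
\def\sg{\operatorname{sg}}

\begin{document}

\title{Resurgence of $q$-holonomic series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that two classes of formal power series defined by linear
$q$-difference equations are resurgent. The first consists of the normalized
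WKB solutions of any system with rational coefficients and distinct nonzero
classical eigenvalues, in any rank and with arbitrary turning points. The
second consists of the expansions at roots of unity of the elements of the
Habiro ring given by a $q$-holonomic, nicely bounded sequence. No
hypergeometric formula or integral representation is assumed. We also answer
two questions of Garoufalidis and L\^e on holonomic elements of the Habiro
ring: both answers are positive when the recursion does not degenerate, and
both are negative in general.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Resurgent series}

The \emph{Borel transform} of a formal power series $F=\sum_{k\ge0}F_kh^k$ is
$$
(\calB F)(p)=\sum_{k\ge0}F_k\frac{p^k}{k!}.
$$
The series $F$ is \emph{Gevrey} if $\calB F$ converges near $p=0$. Resurgence
is the much stronger property that the analytic continuation of this germ
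meets only isolated obstacles. We use the definition of \cite{CNP,KaS}, which
goes back to \'Ecalle \cite{Ec}.

\begin{definition}
Let $\Omega\subset\BC$ be finite. A Gevrey series $F$ is
\emph{$L$-continuable outside $\Omega$} if $\calB F$ continues analytically
along every Lipschitz path of length less than $L$ that starts at $0$ and
afterwards avoids $\Omega$. It is \emph{resurgent} if for every $L$ it is
$L$-continuable outside some finite set $\Omega_L$.
\end{definition}

The Borel transform of \cite{GL} is the derivative of ours, which makes no
difference here. We use one general fact, due to Kamimoto and Sauzin
\cite{KaS}: substituting resurgent series without constant term into a
convergent power series gives a resurgent series. In particular, the quotient
of two resurgent series is resurgent if the denominator has a nonzero constant
term.

\subsection{Holonomic elements of the Habiro ring}

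Let $(q)_n=(1-q)\cdots(1-q^n)$. An element of the Habiro ring $\Lhat$ is a sum
\begin{equation}\label{eq.f}
f(q)=\sum_{n=0}^\infty f_n(q)\,(q)_n,\qquad f_n\in\BZ[q^{\pm1}].
\end{equation}
It has an expansion $f(\zeta e^h)\in\BC[[h]]$ at every root of unity $\zeta$.
The sequence $(f_n)$ is \emph{$q$-holonomic} if
\begin{equation}\label{eq.rec}
a_d(q^n,q)f_{n+d}(q)+\dots+a_0(q^n,q)f_n(q)=0\qquad(n\ge0)
\end{equation}
for some Laurent polynomials $a_j(x,q)$ with $a_d\ne0$. It is \emph{nicely
bounded} if, for some $C$ and all $n>0$, the exponents of $f_n$ lie in
$[-Cn^2,Cn^2]$ and the sum $\|f_n\|_1$ of the absolute values of its
coefficients is at most $C^n$. We call \eqref{eq.rec} \emph{nondegenerate at
$\zeta$} if $a_d(x,\zeta)$ is not identically zero.

Garoufalidis and L\^e \cite{GL} introduced the sets $\Lhat^{\rm hol}$ and
$\Lhat^b$ of sums \eqref{eq.f} with $q$-holonomic and with nicely bounded
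coefficients. They proved that $f(e^h)$ is Gevrey for $f\in\Lhat^b$. Their
Question 1 asks whether $\Lhat^{\rm hol}\subset\Lhat^b$. Their Question 2 asks
whether $f(e^h)$ is resurgent for $f\in\Lhat^{\rm hol}$, that is, whether a
recursion is enough to explain resurgence.

\begin{theorem}\label{thm.1}
Let $f$ be given by \eqref{eq.f} and \eqref{eq.rec}, and let $\zeta$ be a root
of unity. Suppose that $(f_n)$ is nicely bounded, or that \eqref{eq.rec} is
nondegenerate at $\zeta$. Then $f(\zeta e^h)$ is resurgent. All the sets
$\Omega_L$ can be chosen inside one finitely generated subgroup of $\BC$.
\end{theorem}

Section 4 of \cite{GL} presents the Kashaev invariant of a knot, and the
unified invariant of an integral homology sphere, by sequences that are both
$q$-holonomic and nicely bounded. So these invariants are instances of Theorem
\ref{thm.1}. They are special in being $q$-hypergeometric multisums, whereas
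the theorem allows arbitrary polynomials $a_j$.

Some hypothesis beyond holonomicity is necessary.

\begin{theorem}\label{thm.2}
{\rm(a)} If \eqref{eq.rec} is nondegenerate at every point of the unit circle,
then $(f_n)$ is nicely bounded.

{\rm(b)} The element $f=\sum_n(q)_n^2/(q-1)^n$ lies in $\Lhat^{\rm hol}$, and
$f(e^h)$ is not Gevrey. Hence Questions 1 and 2 of \cite{GL}, as stated, have
negative answers.
\end{theorem}

\subsection{WKB solutions of $q$-difference equations}

Consider a system
\begin{equation}\label{eq.qsys}
\Psi(qz)=A(z,q)\Psi(z),\qquad q=e^h,
\end{equation}
where $A$ is a square matrix of rational functions. Suppose that for $z$
outside a finite set $\Sigma\subset\BC^*$, the matrix $A$ is holomorphic at
$(z,1)$ and $A(z,1)$ has distinct nonzero eigenvalues. On the universal cover
of $\BC^*\setminus\Sigma$, choose an eigenvalue $\lambda$ and a function $S$
with $dS=\log\lambda\,dz/z$. A \emph{WKB solution} is a formal solution
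$\Psi=e^{S/h}Y$, where $Y$ is a vector of power series in $h$ with holomorphic
coefficients and nonzero constant term. It is unique up to a factor in
$\BC[[h]]^\times$, so only ratios are meaningful.

\begin{theorem}\label{thm.3}
Let $e^{S/h}Y$ be a WKB solution of \eqref{eq.qsys}, let $Y_i,Y_j$ be
components of $Y$, and let $x,x'$ be points of the universal cover. If
$Y_j(x',0)\ne0$, then $Y_i(x,h)/Y_j(x',h)$ is resurgent.
\end{theorem}

When $i=j$ and $x,x'$ are the ends of a lifted closed path on the spectral
curve, this ratio is the series part of the Voros symbol of the path. Its
logarithm is, up to normalization and the classical term, the quantum period.
Thus the quantum periods of every such quantum curve in $(\BC^*)^2$ are
resurgent, whatever its genus.

\subsection{Earlier work}

The resurgence conjecture of quantum topology is stated in \cite{GL,Ga}. Costin
and Garoufalidis \cite{CG} treated the trefoil, and Andersen and Misteg{\aa}rd
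\cite{AM} treated Seifert fibered homology spheres. \'Ecalle and Sharma
\cite{ES} studied one-dimensional sums of products. A detailed conjectural
picture for hyperbolic knots is given in \cite{GGMW}. Fantini and Wheeler
\cite{FW} proved resurgence and summability for the series attached to the
state integrals of $4_1$ and $5_2$. The proofs in these works start from an
explicit sum or integral.

For differential equations, resurgence of WKB solutions goes back to Voros
\cite{Vo} and \'Ecalle; see Nikolaev \cite{Ni} for Schr\"odinger equations and
Kontsevich and Soibelman \cite{KoS} for the general expectations. For
$q$-difference equations, the published proofs known to us concern explicitly
solvable cases, such as \cite{GK,GHN}. Quantum periods of mirror curves are
studied by formal and numerical methods in \cite{GM}.

We borrow four ideas. Sauzin \cite{Sa} estimated $m$-fold convolutions by
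deforming a simplex along a vector field whose Lipschitz constant does not
depend on $m$; our deformation is modelled on his. The bound on the charge in
Section \ref{sec.paths} is a form of the support property of \cite{KoS}. We
handle multiple eigenvalues by losing less than one derivative per step, as in
the ramified Cauchy problem \cite{HLW}. The use of Jensen's formula in Section
\ref{sec.thm2} is suggested by Boyd's lemma, quoted in \cite{GL}.

\subsection{Further questions}

Our estimates are not uniform as $L\to\infty$, so we do not obtain Borel
summability. The group in Theorem \ref{thm.1} is built from integrals of
$\log\lambda\,dz/z$ on a spectral curve. It need not be discrete, and we do not
determine which of its points are singular.

\begin{question}
Are the series of Theorems \ref{thm.1} and \ref{thm.3} Borel summable in
almost every direction?
\end{question}

\begin{question}
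If $f\in\Lhat^{\rm hol}$ and $f(e^h)$ is Gevrey, is $f(e^h)$ resurgent?
\end{question}

\subsection{Plan of the proof}

A difference equation can be rewritten as an infinite system of differential
equations, with one unknown for each branch of each $\log\lambda$. The $m$-th
term of its Dyson series is an integral over paths that change branch $m$
times, and the Borel variable is dual to the action of the path. To continue
the Borel transform we must deform these paths so that the action follows a
prescribed curve.

Section \ref{sec.paths} constructs this deformation, with bounds that do not
depend on $m$ or on the branches. Section \ref{sec.dyson} sums the Dyson series.
Section \ref{sec.thm3} passes from difference to differential equations and
proves Theorem \ref{thm.3}. Section \ref{sec.thm2}, which is elementary, proves
Theorem \ref{thm.2}. Section \ref{sec.thm1} proves Theorem \ref{thm.1} by means
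of the generating function $\sum f_n(q)(q)_nz^n$. Its Borel transform converges
in a large disc when $z$ is small, and the Dyson series carries this
information to $z=1$.

Throughout, $C$ and $c$ denote positive constants that may change from line to
line.

\section{Deformation of paths on a spectral curve}\label{sec.paths}

\subsection{Sheets}\label{sub.sheets}

Fix a smooth connected affine complex curve $X$ and invertible regular
functions $z,\lambda_0=1,\lambda_1,\dots,\lambda_r$ on it. Assume that $dz$ has
no zeros, and that any two of the $\lambda_j$ are either identical or nowhere
equal. Let $\tX$ be the universal cover. The function $u=\log z$ is a local
coordinate everywhere on $\tX$. Fix two distinct points $x_-,x_+\in\tX$.

A \emph{sheet} is a holomorphic function $\xi$ on $\tX$ with
$e^{-\xi}=\lambda_j$ for some $j$.

A puncture of $X$ is \emph{infinite} if $z$ has a zero or a pole there, and
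\emph{finite} otherwise. Choose a local coordinate $\tau$ at each puncture,
with $z=\tau^k$ at the infinite ones. Choose a smooth metric $ds=\varrho|du|$
on $X$ that equals $|d\tau/\tau|$ near the punctures. It is complete, and norms
of forms refer to it. We have
$$
\varrho\ge c,\qquad |d\log\varrho|\le C,\qquad |d\xi|\le C
$$
for all sheets $\xi$. For two sheets put
$\delta(\xi,\eta)=|\xi-\eta|/\varrho$, the norm of $(\xi-\eta)\,du$.

The function $e^{\eta-\xi}$ is one of finitely many ratios
$\lambda_i/\lambda_j$. Each ratio is identically $1$ or omits the value $1$.
So, given small neighborhoods of the punctures, there is $c>0$ with the
following property.
\begin{itemize}
\item[$(*)$] If $\xi\ne\eta$ and $|\xi-\eta|<c$ at some point, then this point
lies over one of these neighborhoods. There $\xi-\eta$ is one of finitely many
functions of the form $\tau^e\cdot(\text{unit})$ with $e\ge1$.
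\end{itemize}
It follows that everywhere, and for all sheets,
\begin{equation}\label{eq.harnack}
|d(\xi-\eta)|\le C|\xi-\eta|.
\end{equation}
Hence $\varrho$ and $\delta(\xi,\eta)$ change by a bounded factor along an arc
of bounded length.

For a finitely generated subgroup $\Gamma\subset\BC$, fix a norm
$|\cdot|_\Gamma$ on $\Gamma_\BR=\Gamma\otimes_\BZ\BR$, and let
$\per:\Gamma_\BR\to\BC$ be the linear extension of the inclusion. Note that
$\Gamma$ is a lattice in $\Gamma_\BR$ even when it is dense in $\BC$.

\begin{lemma}\label{lem.lattice}
There are a finitely generated group $\Gamma\subset\BC$, constants $c_0,C$, and
for every sheet $\xi$ smooth functions $S_\xi:\tX\to\BC$ and
$\Theta_\xi:\tX\to\Gamma_\BR$, such that:
\begin{itemize}
\item[(a)] $\xi\,du=dS_\xi+\per(d\Theta_\xi)$.
\item[(b)] $S_\xi(x_\pm)=0$ and $\Theta_\xi(x_\pm)\in\Gamma$.
\item[(c)] Wherever $\delta(\xi,\eta)\le c_0$, we have
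$\Theta_\xi-\Theta_\eta\in\Gamma$ and $|S_\xi-S_\eta|\le C\delta(\xi,\eta)$.
\item[(d)] The form $d(\Theta_\xi-\Theta_\eta)$ and its covariant derivative
have norm at most $C\delta(\xi,\eta)$.
\item[(e)] $\Gamma$ is generated by the values at $x_-$ and $x_+$ of finitely
many holomorphic functions on $\tX$ that do not depend on $x_\pm$.
\end{itemize}
\end{lemma}

\begin{proof}
Cover $X$ by finitely many open sets $U$: relatively compact discs, a punctured
disc at each finite puncture, and three sectors at each infinite puncture. Take
a subordinate partition of unity $\chi_U$ which near the punctures depends only
on $\arg\tau$. For each local branch $\xi$ of some $-\log\lambda_j$ we choose a
primitive $P_{U,\xi}$ of $\xi\,du$. On a disc we integrate from the center. At
a finite puncture we integrate radially from the puncture; the integral
converges. On a sector we fix a branch $w$ of $\log\tau$, write
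$\xi=A_1w+A_0+\phi(\tau)$ with $\phi$ holomorphic and $\phi(0)=0$, and put
$$
P_{U,\xi}=k\Big(\tfrac12A_1w^2+A_0w+\int_0^\tau\phi\,\frac{d\tau}{\tau}\Big).
$$

The intersection of the supports of $\chi_U$ and $\chi_{U'}$, for $U\ne U'$, is
covered by finitely many discs and sectors inside $U\cap U'$. On each of these
the branches are $-\log\lambda_j+2\pi in$, where the chosen logarithms have
bounded imaginary part. The \emph{transition constant} $P_{U,\xi}-P_{U',\xi}$
has the form $c_j+nc'$. So all transition constants lie in a finitely generated
group $\Gamma_0$.

Fix also global primitives $P_\xi$ on $\tX$ that are affine in $n$. They lie in
the $\BZ$-span of finitely many functions. The differences $P_\xi-P_{U,\xi}$
are locally constant. Since $\tX$ is connected, they depend modulo $\Gamma_0$
only on $\xi$. After adding finitely many generators, we may assume that they
lie in $\Gamma_0$.

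Now add to the cover small discs centered at the images of $x_\pm$. Change the
partition of unity inside these discs so that the new functions equal $1$ near
the centers. The new transition constants are congruent to $\pm P_\xi(x_\pm)$
modulo $\Gamma_0$. Let $\Gamma$ be generated by $\Gamma_0$ and the numbers
$P_\xi(x_\pm)$. Then (e) holds.

Near a given point, choose $U_0$ such that the point lies in the support of
$\chi_{U_0}$, and put
$$
S_\xi=\sum_U\chi_UP_{U,\xi},\qquad
\Theta_\xi\equiv\sum_U(P_{U_0,\xi}-P_{U,\xi})\otimes\chi_U\pmod\Gamma .
$$
The second formula defines a map $\tX\to\Gamma_\BR/\Gamma$ that does not depend
on $U_0$, and we let $\Theta_\xi$ be a smooth lift of it. Properties (a) and (b)
are immediate.

Near a finite puncture all $\Theta_\xi$ take values in $\Gamma$, so (d) holds
there. Along the radius from a point $x$ to the puncture, at distance $s$ from
$x$, we have $1/\varrho\le Ce^{-s}/\varrho(x)$. We also have
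$|\xi-\eta|\le C(1+s)|\xi-\eta|(x)$, by $(*)$ and the bound on $|d\xi|$.
Integration gives (c).

Away from the finite punctures $\varrho$ is bounded. The quantities in (d) are
at most $C(1+|n-n'|)\le C(1+|\xi-\eta|)$, where $n,n'$ are the local indices of
the two branches. This proves (d) where $|\xi-\eta|\ge c$, and there (c) is
vacuous for small $c_0$. If $0<|\xi-\eta|<c$, then by $(*)$ we are near an
infinite puncture and $\xi,\eta$ have the same $A_1,A_0$. They then have the
same transition constants, so $\Theta_\xi-\Theta_\eta\in\Gamma$. Moreover
$S_\xi-S_\eta=k\int_0^\tau(\xi-\eta)\,d\tau/\tau=O(|\xi-\eta|)$.
\end{proof}

\subsection{Action, charge and defect}

An \emph{itinerary} is a sequence of sheets $(\xi_0,\dots,\xi_m)$. No constant
in this section depends on $m$ or on the itinerary. A \emph{path} is an
absolutely continuous map $x:[0,m+1]\to\tX$ from $x_-$ to $x_+$. We write
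$x_a=x(a)$ for integers $a$, and $\xi^t=\xi_a$ for $a\le t<a+1$.

A path is determined by its velocity $v=(u\circ x)'$. The velocities of paths
form an open subset of the affine space $\{\int v\,dt=u(x_+)-u(x_-)\}$ in
$L^1$. We use the norm
$$
\|v\|=\int\mu(t)|v(t)|\,dt,\qquad \mu(t)=1+|\xi^t(x_-)|.
$$
Let $s(t)$ be the arc length up to time $t$, and $\ell$ the total length. The
\emph{action} and the \emph{charge} of a path are
$$
\Phi=\sum_{a=0}^m\int_{x_a}^{x_{a+1}}\xi_a\,du\in\BC,\qquad
Q=\sum_{a=0}^m\int_{x_a}^{x_{a+1}}d\Theta_{\xi_a}\in\Gamma_\BR .
$$
They depend only on the \emph{break points} $x_1,\dots,x_m$, and $\Phi$ is
holomorphic on $\tX^m$.

Let $J(t)=\sum_{1\le a\le t}(\xi_a-\xi_{a-1})(x_a)$ be the sum of the jumps up
to time $t<m+1$. Fix a small number $b\le\dist(x_-,x_+)$, and put
$$
\kappa(t,t')=\frac{\max\{0,\,1-|s(t)-s(t')|/8b\}}{\varrho(x(t))+\varrho(x(t'))},
\qquad
D=\iint\kappa(t,t')\,|J(t)-J(t')|\,ds(t)\,ds(t').
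$$
We call $D$ the \emph{defect}. It measures how far the path is from following
the sheets continuously.

\begin{lemma}\label{lem.windows}
One can cut $[0,m+1]$ into consecutive intervals $W_k$, and choose sheets
$\eta_k$, so that
$$
\sum_k\int_{W_k}\delta(\xi^t,\eta_k)\,ds+\sum_k\delta(\eta_k,\eta_{k+1})\le CD .
$$
The $k$-th term of the second sum is evaluated at the common end of $W_k$ and
$W_{k+1}$.
\end{lemma}

\begin{proof}
Choose intervals of arc length between $b$ and $2b$. Let
$W_k^+=W_k\cup W_{k+1}$, with $W_k^+=W_k$ for the last one. Let $D_k$ be the
contribution of $W_k^+\times W_k$ to $D$, so that $\sum D_k\le D$. On this set
$\kappa$ is comparable to $1/\varrho$. By averaging, there is a non-integer
$t_k\in W_k$ with
$$
\int_{W_k^+}|J(t)-J(t_k)|\,\varrho^{-1}ds\le CD_k .
$$
Put $\eta_k=\xi^{t_k}$ and $e(t)=(\xi^t-\eta_k)(x(t))$. The function $e$
vanishes at $t_k$ and has the same jumps as $J$. By \eqref{eq.harnack}, on
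$W_k^+$ we have
$$
|e(t)|\le|J(t)-J(t_k)|+C\int_{W_k^+}|e|\,ds .
$$
We choose $b$ so that $4bC\le1/2$ for this constant $C$. Integration then gives
$\int_{W_k^+}\delta(\xi^t,\eta_k)\,ds\le CD_k$. Hence
$\int_{W_{k+1}}\delta(\eta_k,\eta_{k+1})\,ds\le C(D_k+D_{k+1})$. The last
integrand changes by a bounded factor on $W_{k+1}$, and the lemma follows.
\end{proof}

A \emph{displacement} of a path is an absolutely continuous function $V(t)$
that vanishes at both ends. It is the infinitesimal variation in which
$u(x(t))$ changes by $V(t)$, and $v$ changes by $V'$. We denote the resulting
derivatives by a dot.

\begin{lemma}\label{lem.defect}
{\rm(a)} There is $c_1>0$ such that, if $D\le c_1$, some $\omega\in\Gamma$
satisfies $|\Phi-\omega|+|Q-\omega|_\Gamma\le CD$.

{\rm(b)} If a displacement satisfies $\varrho|V|\le1$ and $|V'|\le|v|$, then
$|\dot Q|_\Gamma\le CD$.
\end{lemma}

\begin{proof}
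(a) Replace $\xi^t$ by $\eta_k$ on each $W_k$. By Lemmas \ref{lem.windows} and
\ref{lem.lattice}(d), the new action $\Phi'$ and charge $Q'$ differ from $\Phi$
and $Q$ by $O(D)$. If $D$ is small, every $\delta(\eta_k,\eta_{k+1})$ is at most
$c_0$. Parts (a), (b) and (c) of Lemma \ref{lem.lattice} then show, by
telescoping, that $Q'\in\Gamma$ and $|\Phi'-\per Q'|\le CD$.

(b) Let $F_\xi(t)$ be the value of $d\Theta_\xi$ on the tangent vector at $x(t)$
with $du$-component $V(t)$. It vanishes at both ends, and
$\dot Q=\sum_a\int_a^{a+1}dF_{\xi_a}$. This tangent vector and its covariant
derivative with respect to arc length are bounded. So Lemma
\ref{lem.lattice}(d) gives
$$
|F_\xi-F_\eta|_\Gamma\le C\delta(\xi,\eta),\qquad
|d(F_\xi-F_\eta)|_\Gamma\le C\delta(\xi,\eta)\,ds .
$$
By Lemma \ref{lem.windows}, $\dot Q=\sum_k\int_{W_k}dF_{\eta_k}+O(D)$, and this
sum telescopes to $O(D)$.
\end{proof}

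\subsection{The deformation}

We will construct a displacement that changes the action at a rate comparable
to $D$. By Lemma \ref{lem.defect}(b), the charge then moves at most a constant
times as fast as the action. So only finitely many points of $\Gamma$ can
obstruct the motion.

\begin{proposition}\label{prop.flow}
Given $B,L>0$, there is a finite set $\Omega\subset\Gamma$, containing $0$, with
the following property. Let $\epsilon>0$, and let $\gamma:[0,2]\to\BC$ be a
Lipschitz curve with $|\gamma'|\le L$ and $\dist(\gamma,\Omega)\ge\epsilon$.
Then every path with $\ell,\|v\|,|Q|_\Gamma\le B$ and $\Phi=\gamma(0)$ has a
deformation $v^\theta$, $0\le\theta\le2$, with $v^0=v$, such that:
\begin{itemize}
\item[(a)] The action of $v^\theta$ is $\gamma(\theta)$.
\item[(b)] If $v$ vanishes on $[a,a+1]$, then so does $v^\theta$.
\item[(c)] All deformed paths lie in a compact set $K\subset\tX$.
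\item[(d)] In the norm $\|\cdot\|$, $v^\theta$ is locally Lipschitz, with
constant $C$, as a function of $v$, of $\theta$ and of $\gamma'\in L^1$.
\end{itemize}
Here $K$ and $C$ depend on $B,L,\epsilon$, but not on the itinerary.
\end{proposition}

\begin{proof}
\emph{The vector field.} For a number $\nu>0$ to be chosen, let
$\sg(g)=\bar g/\max\{|g|,\nu\}$. Define $V$ by $V(0)=0$ and
$$
V'(t)=\varrho(x(t))\,|v(t)|\int\kappa(t,t')\,\sg\big(J(t)-J(t')\big)\,ds(t').
$$
The integrand is antisymmetric in $t,t'$. So $V(t)$ is its integral over the
pairs of times that lie on opposite sides of $t$. In particular $V$ is a
displacement, and
\begin{equation}\label{eq.V}
\varrho|V|\le C,\qquad |V'|\le C|v|,
\end{equation}
with $C$ independent of $\nu$. Summation by parts shows that
$\dot\Phi=\int JV'\,dt$. By antisymmetry this equals
$$
E=\frac12\iint\kappa(t,t')\,g\,\sg(g)\,ds(t)\,ds(t'),\qquad g=J(t)-J(t').
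$$
Since $g\sg(g)\ge|g|-\nu$, we have $E\ge D/2-C\nu\ell$. We solve the equation
\begin{equation}\label{eq.flow}
\frac{dv}{d\theta}=\gamma'(\theta)\,\frac{V'}{E}.
\end{equation}
As long as the solution exists, (a) holds because $\Phi$ is holomorphic, and (b)
holds by \eqref{eq.V}.

\emph{The choice of constants.} As long as $E\ge D/4$, Lemma
\ref{lem.defect}(b) and \eqref{eq.V} give $|dQ/d\theta|_\Gamma\le C_1L$, where
$C_1$ does not depend on $\nu$ or $\epsilon$. Put
$$
B_1=B+2C_1L,\qquad \Omega=\{\omega\in\Gamma:|\omega|_\Gamma\le B_1+2\}.
$$
By Lemma \ref{lem.defect}(a) there is $D_0>0$, depending on $\epsilon$, such that
$D\ge D_0$ whenever $|Q|_\Gamma<B_1+1$ and $\dist(\Phi,\Omega)>\epsilon/2$. As
long as $E\ge D_0/4$, the bounds \eqref{eq.V} and $|d\log\varrho|\le C$ show
that $\log\ell$ and $\log\|v\|$ grow at a rate of at most $C_2=CL/D_0$. Put
$B_2=Be^{2C_2}$. Finally choose $\nu$ so that $E\ge D/2-D_0/4$ whenever
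$\ell<B_2+1$.

On the open set of paths defined by
\begin{equation}\label{eq.open}
|Q|_\Gamma<B_1+1,\qquad \dist(\Phi,\Omega)>\epsilon/2,\qquad \ell,\|v\|<B_2+1,
\end{equation}
we now have $E\ge D/4\ge D_0/4$. Hence a solution of \eqref{eq.flow} stays in
the subset where $|Q|_\Gamma\le B_1$, $\dist(\Phi,\Omega)\ge\epsilon$ and
$\ell,\|v\|\le B_2$. As the metric is complete, all paths in \eqref{eq.open} lie
in one compact set $K$, and this subset is closed in $L^1$.

\emph{The Lipschitz bound.} Near $K$, the function $u$ is a coordinate on discs
of a fixed radius. So, on \eqref{eq.open}, the quantities $x(t)$, $s(t)$ and
$\kappa(t,t')$ are locally Lipschitz functions of $v$, uniformly in $t,t'$. The
same is true of
$$
J(t)=\xi^t(x(t))-\xi_0(x_-)-\int_0^t(\pt_u\xi^{t'})(x(t'))\,v(t')\,dt',
$$
because there are only finitely many functions $\pt_u\xi$. This formula also
gives $|J(t)-J(t')|\le C(\mu(t)+\mu(t'))$.

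Thus $V'$ is the product of $|v|$ with a bounded function that depends on $v$ in
a Lipschitz way in the supremum norm. The function $g\sg(g)$ is Lipschitz in
$g$ and is at most $C(\mu(t)+\mu(t'))$, so $E$ is locally Lipschitz for
$\|\cdot\|$. Therefore $V'/E$ is bounded and locally Lipschitz on
\eqref{eq.open}, with constants independent of the itinerary. The solution
exists on $[0,2]$, and Gronwall's inequality gives (d).
\end{proof}

\section{The Dyson series in the Borel plane}\label{sec.dyson}

\subsection{An infinite system}

For $F=\sum F_kh^k$ with coefficients holomorphic on $\tX$, and for $K$ compact,
let
$$
\|F\|_{K,R}=\sum_k\sup_K|F_k|\,\frac{R^k}{k!}.
$$
We omit $K$ when the coefficients are constant. This norm bounds $\calB F$ on
$|p|\le R$. It is submultiplicative, and
\begin{equation}\label{eq.norms}
\|h^jF\|_{K,R}\le\frac{R^j}{j!}\|F\|_{K,R},\qquad
\|F\|_{K,R}\le R^{-1}\|hF\|_{K,2R}.
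\end{equation}
Cauchy's estimates give two more bounds:
\begin{equation}\label{eq.cauchy}
\|F\|_{K,R}\le e^{R/\epsilon}\sup_{K\times\{|h|\le\epsilon\}}|F|,\qquad
\|F(u+th)\|_{K,R}\le e^{|t|R/\epsilon}\|F\|_{K',R}.
\end{equation}
In the first, $F$ is holomorphic for $|h|\le\epsilon$. In the second, $K'$
contains the coordinate discs of radius $\epsilon$ around the points of $K$.

Let $\calE$ be the ring of series all of whose norms are finite. It contains
the functions holomorphic near $\tX\times\{0\}$, and it is closed under $\pt_u$.
By \eqref{eq.norms}, a matrix over $\calE$ whose constant term is invertible is
invertible over $\calE$.

Let $\calI$ be a countable set. To each $\a\in\calI$ attach a sheet $\xi_\a$ and
a \emph{level} in $\{1,\dots,r\}$. Call a sheet, or an index, \emph{slow} if the
sheet is identically zero, and \emph{fast} otherwise. A fast sheet has no zeros,
because $\lambda_0=1$. We consider the system
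\begin{equation}\label{eq.ode}
(h\pt_u+\xi_\a)\,y_\a=\sum_{\a'}M_{\a\a'}\,y_{\a'},\qquad M_{\a\a'}\in\calE,
\end{equation}
under two hypotheses:
\begin{itemize}
\item[(H1)] $\sup_{\a'}\sum_\a\|M_{\a\a'}\|_{K,R}<\infty$ for all $K$ and $R$.
\item[(H2)] $M_{\a\a'}$ is divisible by $h$, unless $\a$ has lower level than
$\a'$.
\end{itemize}
A formal solution $y$ is \emph{Gevrey} if for every $K$ there is $R>0$ with
$\sum_\a\|y_\a\|_{K,R}<\infty$. A \emph{subsum} of $y$ is the sum of the $y_\a$
over a subset of $\calI$.

\begin{proposition}\label{prop.main}
{\rm(a)} Let $y$ be a Gevrey solution of \eqref{eq.ode}, and let $L\ge1$. If
$\sum_\a\|y_\a(x_-)\|_{L+1}<\infty$, then every subsum of $y(x_+)$ is
$L$-continuable outside a finite subset of $\Gamma$.

{\rm(b)} Suppose that all $M_{\a\a'}$ are divisible by $h$ and that exactly one
index is slow. Then there is a Gevrey solution whose subsums are resurgent at
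every point other than $x_-$. Its constant term is nowhere zero in the slow
component and is zero in the others.
\end{proposition}

The rest of this section proves Proposition \ref{prop.main}.

\subsection{Chains}

Fix an itinerary. A Lipschitz $m$-chain $\mathsf c$ in $\tX^m$ is
\emph{admissible for $p$} if each face of its boundary lies in $\{\Phi=p\}$ or
in a diagonal $\{x_a=x_{a+1}\}$, $0\le a\le m$. Here $x_0=x_-$ and
$x_{m+1}=x_+$. In a Lipschitz family of such chains we require each face to keep
its type. Write $u_a=u(x_a)$. For a series $F$ with coefficients holomorphic on
$\tX^m$, put
$$
\la\mathsf c,F\ra=\int_{\mathsf c}(\calB F)(x_1,\dots,x_m;\,p-\Phi)\,
du_1\wedge\dots\wedge du_m ,
$$
provided $p-\Phi$ stays in the disc of convergence of $\calB F$. The
\emph{mass} of $\mathsf c$ is $\int_{\mathsf c}|du_1\wedge\dots\wedge du_m|$.

\begin{lemma}\label{lem.stokes}
Let $\mathsf c_p$ be a Lipschitz family of chains, admissible for $p$ in a disc.
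Then $\la\mathsf c_p,F\ra$ is holomorphic in $p$, and it equals
$\pt_p\la\mathsf c_p,hF\ra$. It does not change under a Lipschitz deformation of
the family.
\end{lemma}

\begin{proof}
Consider the form $\calB(hF)(p-\Phi)\,du_1\wedge\dots\wedge du_m$ on
$\tX^m\times\BC$. It restricts to zero on the diagonals and on $\{\Phi=p\}$. Its
differential is $(\calB F)(p-\Phi)\,dp\wedge du_1\wedge\dots\wedge du_m$. By
Stokes' theorem, along any one-parameter family of admissible chains, the change
of $\la\mathsf c,hF\ra$ is $\int\la\mathsf c,F\ra\,dp$. The integrand is
continuous, again by Stokes' theorem. All assertions follow.
\end{proof}

We now construct chains for small $p$. Fix a smooth curve $\beta:[0,1]\to\tX$
from $x_-$ to $x_+$. Let $\Pi$ be the polytope
$$
\Pi=\Big\{(t_0,\dots,t_m)\in\BR_{\ge0}^{m+1}:\ \sum_{\xi_a\text{ slow}}t_a=1,\
\sum_{\xi_a\text{ fast}}t_a\le1\Big\}.
$$
It is empty if no sheet of the itinerary is slow. Its \emph{lid} is the face on
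which the second sum equals $1$. Radial projection embeds $\Pi$ in the simplex
$\sum t_a=1$. We orient that simplex, and so $\Pi$, by the coordinates
$t_0,\ t_0+t_1,\ \dots,\ t_0+\dots+t_{m-1}$.

Given a point of $\Pi$, let $\psi:[0,m+1]\to[0,1]$ start at $0$ and have slope
$t_a$ on $[a,a+1]$ if $\xi_a$ is slow, and slope $0$ otherwise. We look for a path
with $x(t)$ near $\beta(\psi(t))$ and
\begin{equation}\label{eq.initial}
u(x(t))=u(\beta(\psi(t)))+p\int_0^tg-p\,\psi(t)\int_0^{m+1}g .
\end{equation}
Here $g(t)=t_a/\xi_a(x(t))$ on $[a,a+1]$ if $\xi_a$ is fast, and $g(t)=0$
otherwise.

Near $\beta$ every fast sheet satisfies $|\xi|\ge c(1+|\xi(x_-)|)$ and
$|\pt_u\xi|\le C$. So the right side of \eqref{eq.initial} is a contraction in
the supremum norm for $|p|\le2p_0$, where $p_0>0$ does not depend on the
itinerary. The velocity of the solution is
$$
v=\Big((u\circ\beta)'(\psi)-p\int_0^{m+1}g\Big)\psi'+pg .
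$$
The same bounds show that, in the norm $\|\cdot\|$, it is uniformly bounded and
uniformly Lipschitz in $p$ and in $(t_a)\in\ell^1$. Lemma \ref{lem.lattice}(d)
with $\eta=0$ gives $|Q|_\Gamma\le C\|v\|$ for these paths. So all of them satisfy
$\ell,\|v\|,|Q|_\Gamma\le B$ for a single constant $B$.

The break points of these paths define a chain
$\mathsf c_p(\xi_0,\dots,\xi_m):\Pi\to\tX^m$. On it
$\Phi=p\sum_{\text{fast}}t_a$, so $\Phi=p$ on the lid. On the face $t_a=0$ the
path is constant on $[a,a+1]$. By uniqueness in \eqref{eq.initial}, this face is
the chain of the itinerary with $\xi_a$ omitted. In particular $\mathsf c_p$ is
admissible for $p$.

To estimate the mass, use the increments $u_{a+1}-u_a=\int_a^{a+1}v\,dt$,
$0\le a<m$, as coordinates. Each column of the Jacobian matrix then has
$\ell^1$-norm at most $C$, so the determinant is at most $C^m$. The polytope is
a product of two simplices, of total volume at most $2^m/m!$. Thus
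\begin{equation}\label{eq.mass}
\operatorname{mass}(\mathsf c_p)\le C^m/m! .
\end{equation}

\subsection{Convergence and continuation}\label{sub.cont}

Let $w=(w_\a)$ be series with constant coefficients and
$\sum_\a\|w_\a\|_{L+1}<\infty$. Put
\begin{equation}\label{eq.Im}
I_{m,\a}(p)=\sum_{\a_0,\dots,\a_{m-1}}
\big\la\mathsf c_p(\xi_{\a_0},\dots,\xi_{\a_m}),\
M_{\a_m\a_{m-1}}(x_m)\cdots M_{\a_1\a_0}(x_1)\,w_{\a_0}\big\ra,\qquad \a_m=\a .
\end{equation}
The \emph{Dyson series} of $w$ is $\sum_{m\ge0}\pt_p^mI_{m,\a}$.

\begin{lemma}\label{lem.cont}
The Dyson series converges normally for $|p|\le p_0$, also after summation over
$\a$. There is a finite set $\Omega\subset\Gamma$ such that its subsums continue
analytically along every Lipschitz curve of length less than $L$ that starts at
$0$ and afterwards avoids $\Omega$.
\end{lemma}

\begin{proof}
By (H2), one of any $r$ consecutive factors $M$ in \eqref{eq.Im} is divisible by
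$h$. So by (H1) and \eqref{eq.norms}, for every compact set $K$,
\begin{equation}\label{eq.amplitude}
\sum_{\a_0,\dots,\a_m}
\big\|M_{\a_m\a_{m-1}}(x_m)\cdots M_{\a_1\a_0}(x_1)\,w_{\a_0}\big\|_{K^m,L+1}
\le\frac{C^{m+1}}{\lfloor m/r\rfloor!}.
\end{equation}
Cauchy's estimate for $\pt_p^m$ costs a factor $C^mm!$, which is cancelled by
\eqref{eq.mass}. Hence for $|p|\le p_0$,
\begin{equation}\label{eq.term}
\sum_\a|\pt_p^mI_{m,\a}|\le C^{m+1}/\lfloor m/r\rfloor! .
\end{equation}
This proves the first assertion.

Take $\Omega$ from Proposition \ref{prop.flow}. Given a curve as in the
statement, remove a short initial arc. There remains a curve
$\gamma:[0,1]\to\BC$ with $|\gamma(0)|<p_0/2$, $|\gamma'|\le L$ and
$\dist(\gamma,\Omega)\ge2\epsilon$, for some $0<\epsilon<\min\{1,p_0/2\}$. For
$\theta\in[0,1]$ and $|p-\gamma(\theta)|<\epsilon$, define a curve on $[0,2]$ as
follows. It follows $\gamma$ until time $\theta$, rests until time $1$, and then
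moves straight to $p$.

Deform the paths on the lid of $\mathsf c_{\gamma(0)}$ along this curve, by
Proposition \ref{prop.flow}. Let $\mathsf c_p^\theta$ be the chain
$\mathsf c_{\gamma(0)}$ together with the chain swept out by the lid. (If no
sheet is fast, there is no lid and the chain does not change.) By parts (a) and
(b) of the proposition, $\mathsf c_p^\theta$ is admissible for $p$. On it
$|p-\Phi|<L+1$. By part (c) it lies in $K^m$, for one compact set $K$. By part
(d), the proof of \eqref{eq.mass} applies to the swept chain, whose parameter
space has volume at most $2^m/(m-1)!$. So $\mathsf c_p^\theta$ satisfies
\eqref{eq.mass}, with a constant that depends on $\gamma$ but not on the
itinerary.

Use $\mathsf c_p^\theta$ in place of $\mathsf c_p$ in \eqref{eq.Im}. By Lemma
\ref{lem.stokes}, each term is holomorphic for $|p-\gamma(\theta)|<\epsilon$ and
is locally independent of $\theta$. For $\theta=0$ it agrees with the original
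term, as one sees by sliding the starting point of the deformation from
$\gamma(0)$ to $p$. We have therefore continued each term along $\gamma$. The
estimate \eqref{eq.term} holds on the discs $|p-\gamma(\theta)|\le\epsilon/2$,
so the sum continues as well.
\end{proof}

\subsection{Proof of Proposition \ref{prop.main}}

(a) By Lemma \ref{lem.cont}, it is enough to show that near $p=0$ the function
$\calB y_\a(x_+)$ equals the Dyson series of $w=y(x_-)$. Define $I'_{m,\a}$ as in
\eqref{eq.Im}, but with $y_{\a_0}(x_1)$ in place of $w_{\a_0}$, and with the
itinerary $(0,\xi_{\a_1},\dots,\xi_{\a_m})$. Then $I'_{0,\a}=\calB y_\a(x_+)$.
We claim that
\begin{equation}\label{eq.duhamel}
\pt_pI'_{m,\a}=I'_{m-1,\a}-I_{m-1,\a}\qquad(m\ge1).
\end{equation}

Apply Stokes' theorem on $\mathsf c_p(0,\xi_{\a_1},\dots,\xi_{\a_m})$ to the form
$$
\calB\big(h\,M_{\a_m\a_{m-1}}(x_m)\cdots M_{\a_2\a_1}(x_2)\,y_{\a_1}(x_1)\big)
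(p-\Phi)\;du_2\wedge\dots\wedge du_m ,
$$
and sum over $\a_1,\dots,\a_{m-1}$. Here $\pt\Phi/\pt u_1=-\xi_{\a_1}(x_1)$. So,
by \eqref{eq.ode}, the integral of the differential is $I'_{m,\a}$. The form
vanishes on the lid and on the faces $t_a=0$ with $a\ge2$. The face $t_1=0$
contributes $I'_{m-1,\a}$ and the face $t_0=0$ contributes $-I_{m-1,\a}$, each
with an extra factor $h$ in the integrand. Differentiation in $p$ removes this
factor, by Lemma \ref{lem.stokes}. This proves \eqref{eq.duhamel}.

It follows that
$\calB y_\a(x_+)=\sum_{k<m}\pt_p^kI_{k,\a}+\pt_p^mI'_{m,\a}$. Since $y$ is Gevrey,
the proof of \eqref{eq.term} applies to $I'_{m,\a}$ on a small disc. So the
remainder tends to $0$.

(b) Let $w_\a=1$ for the slow index and $w_\a=0$ otherwise. Let $F_{m,\a}$ be the
series with $\calB F_{m,\a}=I_{m,\a}$. By Lemma \ref{lem.stokes}, multiplying the
integrand of \eqref{eq.Im} by $h$ multiplies $F_{m,\a}$ by $h$. In particular
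$F_{m,\a}$ is divisible by $h^m$. The same lemma shows that $F_{m,\a}$ does not
depend on $\beta$. The construction \eqref{eq.initial} does not need
$x_+\ne x_-$, so we may regard $F_{m,\a}$ as a function of $x_+\in\tX$.

Let $x_+$ move, and repeat the proof of Lemma \ref{lem.stokes}. Now $\Phi$ has
derivative $\xi_\a(x_+)$ with respect to $u=u(x_+)$, and the form no longer
vanishes on the diagonal $x_m=x_+$. If $\mathsf c'$ denotes the face $t_m=0$, we
obtain holomorphy in $x_+$ and
$$
\pt_u\la\mathsf c,hF\ra+\xi_\a(x_+)\la\mathsf c,F\ra
=\la\mathsf c',hF|_{x_m=x_+}\ra .
$$
Therefore $(h\pt_u+\xi_\a)F_{m,\a}=h\sum_{\a'}M_{\a\a'}F_{m-1,\a'}$, where
$F_{-1,\a}=0$. The estimate \eqref{eq.term} is locally uniform in $x_+$. Hence
$y_\a=\sum_mh^{-m}F_{m,\a}$ converges coefficientwise to a Gevrey solution, whose
Borel transform is the Dyson series. Lemma \ref{lem.cont} applies for every $L$,
and gives resurgence.

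At $p=0$, the chain of an itinerary with a fast sheet has mass zero. So the fast
components of $y$ have constant term $0$. The slow component has constant term
$\exp\int_{x_-}^{x_+}(M_{\a\a}/h)|_{h=0}\,du$. \qed

\section{Proof of Theorem \ref{thm.3}}\label{sec.thm3}

\subsection{From difference to differential equations}

Consider a system
\begin{equation}\label{eq.diff}
Y(u+h)=AY(u),
\end{equation}
where $A$ is an $r\times r$ matrix over $\calE$ whose constant term is upper
triangular, with diagonal part
$\Lambda=\operatorname{diag}(\lambda_1,\dots,\lambda_r)$.

\begin{lemma}\label{lem.suspend}
There is a system \eqref{eq.ode} that satisfies {\rm(H1)} and {\rm(H2)}, with
$\calI=\{1,\dots,r\}\times\BZ$ and $\xi_{(j,n)}=-\log\lambda_j-2\pi in$, such
that:
\begin{itemize}
\item[(a)] Every formal solution $Y$ of \eqref{eq.diff} has the form
$Y_j=\sum_ny_{(j,n)}$ for a solution $y$ of \eqref{eq.ode}. If
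$\|Y\|_{K',R}<\infty$ for a neighborhood $K'$ of $K$, then
$\sum_\a\|y_\a\|_{K,R}<\infty$.
\item[(b)] For every Gevrey solution $y$, the same formula gives a solution of
\eqref{eq.diff}.
\item[(c)] If the constant term of $A$ is diagonal, then all $M_{\a\a'}$ are
divisible by $h$.
\end{itemize}
\end{lemma}

\begin{proof}
For $0\le t\le1$ put
$$
T(t)=\Lambda^t\big(1+(3t^2-2t^3)(\Lambda^{-1}A-1)+t(1-t)^2N\big),\qquad
N=A^{-1}(\log\Lambda)A-\log\Lambda-hA^{-1}\pt_uA .
$$
At $h=0$ the second factor of $T$ is upper triangular and unipotent, so $T$ is
invertible over $\calE$. We have $T(0)=1$ and $T(1)=A$. Let
$$
M(t)=T^{-1}(\pt_tT-h\pt_uT)-\log\Lambda .
$$
Then $M(0)=M(1)=N$. The constant term of $M(t)$ is strictly upper triangular,
and it vanishes in case (c). Since $M$ is smooth on $[0,1]$ with equal end
values, its Fourier coefficients $\widehat M(n)$ are $O(n^{-2})$ in every norm.
Put $M_{(j,n)(j',n')}=\widehat M(n-n')_{jj'}$, and give $(j,n)$ the level $j$.
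Then (H1), (H2) and (c) hold.

Given $Y$, the function $\mathbf y(t)=T(t)^{-1}Y(u+th)$ satisfies
\begin{equation}\label{eq.pde}
(h\pt_u-\pt_t-\log\Lambda)\,\mathbf y=M\mathbf y,\qquad
\mathbf y(0)=\mathbf y(1)=Y .
\end{equation}
So its Fourier coefficients solve \eqref{eq.ode}. By \eqref{eq.cauchy} they are
$O(n^{-2})$ in the norm $\|\cdot\|_{K,R}$. This proves (a).

Conversely, a Gevrey solution $y$ is the sequence of Fourier coefficients of a
series $\mathbf y(t)$ with continuous periodic coefficients. It satisfies
\eqref{eq.pde} in the sense of distributions, and hence classically. Then
$\pt_t(T\mathbf y)=h\pt_u(T\mathbf y)$, so $T\mathbf y=Y(u+th)$. Setting $t=1$
gives (b).
\end{proof}

\subsection{WKB solutions}

Let $X$ be a connected finite unramified cover of $\BC^*\setminus\Sigma$ on
which the eigenvalues of $A(z,1)$ are single valued. On $\tX$, choose a
holomorphic invertible matrix $Z$ that diagonalizes $A(z,1)$. Then $e^{S/h}Y$
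solves \eqref{eq.qsys} if and only if $Z^{-1}Y$ solves \eqref{eq.diff} with the
matrix
$$
e^{-(S(u+h)-S(u))/h}\,Z(u+h)^{-1}A(z,e^h)\,Z(u).
$$
This matrix is holomorphic near $\tX\times\{0\}$. Its constant term is diagonal,
and its entries are the eigenvalues of $A(z,1)$ divided by $\lambda$. They
satisfy the assumptions of Section \ref{sub.sheets}, and exactly one of them is
$1$.

Choose $x_-$ different from $x$ and $x'$. Lemma \ref{lem.suspend} and
Proposition \ref{prop.main}(b) give a WKB solution whose components at $x$ and
$x'$ are resurgent. The lowest nonzero coefficient of any formal solution $Y$
lies in the $\lambda$-eigenline and satisfies a fixed linear differential
equation of first order. So every WKB solution is a multiple of ours by an
element of $\BC[[h]]^\times$, and has the same ratios. These ratios are resurgent
by \cite{KaS}. \qed

\section{Proof of Theorem \ref{thm.2}}\label{sec.thm2}

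Comparing extreme exponents in \eqref{eq.rec} shows that the exponents of $f_n$
lie in $[-Cn^2,Cn^2]$. The issue is the size of the coefficients.

\begin{lemma}\label{lem.jensen}
Suppose that \eqref{eq.rec} is nondegenerate at every point $\zeta$ of a compact
subset of the unit circle. Then, uniformly for these $\zeta$,
\begin{equation}\label{eq.local}
|f_n(\zeta e^h)|\le C^n\qquad(n\ge1,\ |h|\le1/n).
\end{equation}
\end{lemma}

\begin{proof}
Put $b_k(q)=a_d(q^k,q)$. For a large $k_0$, put $F_n=f_n\prod_{k=k_0}^{n-d}b_k$.
For large $n$, \eqref{eq.rec} expresses $F_{n+d}$ as a combination of
$F_n,\dots,F_{n+d-1}$ with coefficients of bounded norm $\|\cdot\|_1$. So $(F_n)$
is nicely bounded, and $|F_n(\zeta e^h)|\le C^n$ for $|h|\le2/n$.

Fix $h$ with $|h|\le1/n$. For $k_0\le k\le n$, the function
$\phi_k(w)=b_k(\zeta e^{h+w/k})$ has the form $a_d(x_0e^w,q_0e^{\epsilon w})$,
where
$$
e^{-1}\le|x_0|\le e,\qquad |q_0-\zeta|\le2/k_0,\qquad 0\le\epsilon\le1/k_0 .
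$$
If $k_0$ is large, the functions of this form make up a compact family of entire
functions that does not contain $0$. So they have a bounded number of zeros in
the unit disc, and the mean of $\log|\phi_k|$ on the unit circle is bounded below.
By Jensen's formula, the mean of $\log|\phi_k|$ on $|w|=k/n$ is at least
$-C-C\log(n/k)$.

The value $\log|f_n(\zeta e^h)|$ is at most its mean on the circle of radius $1/n$
around $h$. This mean is at most
$$
Cn+\sum_{k\le n}\big(C+C\log(n/k)\big)\le Cn. \qedhere
$$
\end{proof}

For part (a) of Theorem \ref{thm.2}, the lemma gives $|f_n|\le C^n$ on the unit
circle. This bounds each of the $O(n^2)$ coefficients of $f_n$.

For part (b), let $f_n=(q)_n/(q-1)^n$. This is a polynomial with integer
coefficients, and $(q-1)f_{n+1}=(1-q^{n+1})f_n$. We have
$$
f_n(q)\,(q)_n=\prod_{j=1}^n(1+q+\dots+q^{j-1})(q^j-1).
$$
At $q=e^h$ this series has nonnegative coefficients, and it starts with
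$n!^2h^n$. So the coefficient of $h^n$ in $f(e^h)$ is at least $n!^2$. Thus
$f(e^h)$ is not Gevrey, and $f\notin\Lhat^b$ by \cite[Theorem 6]{GL}. \qed

\section{Proof of Theorem \ref{thm.1}}\label{sec.thm1}

\subsection{The generating function}

Either hypothesis of Theorem \ref{thm.1} implies \eqref{eq.local}. Let $N$ be the
order of $\zeta$. Rescaling $h$ does not affect the conclusion, so we put
$q=\zeta e^{h/N}$. The term $g_n=f_n(q)(q)_n$ is divisible by
$h^{\lfloor n/N\rfloor}$. Hence
$$
G(z,h)=\sum_{n\ge0}g_nz^n\in\BC[z][[h]],
$$
and the series we want is $G(1,h)$. We may assume that $G\ne0$.

By \eqref{eq.local}, $|g_n|\le C^n$ for $|h|\le1/n$. So the coefficient of $h^k$
in $g_n$ is at most $C^nn^k$ for $n\ge1$. This has two consequences.
\begin{itemize}
\item[(G1)] For every compact $K\subset\BC$ there is $R>0$ with
$\|G\|_{K,R}<\infty$. Indeed, only the terms with $n<N(k+1)$ contribute to the
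coefficient of $h^k$.
\item[(G2)] For every $R$ there is a disc $K$ around $z=0$ with
$\|G\|_{K,R}<\infty$. Indeed, $\|g_n\|_R\le C^ne^{nR}$.
\end{itemize}

\subsection{The difference equation}

The sequence $(g_n)$ is $q$-holonomic. Multiplying its recursion by $z^n$ and
summing gives a nontrivial linear relation over $\BC(q,z)$ between $1$ and
finitely many of the series $G(q^iz)$. So all these series span a space of
finite dimension. Let $\sigma$ be the shift $z\mapsto q^Nz$, that is,
$u\mapsto u+h$. We obtain a finite nontrivial relation
\begin{equation}\label{eq.relation}
\sum_{i\in\BZ}c_i(z,h)\,\sigma^iG=0,
\end{equation}
where the $c_i$ are polynomial in $z$ and entire in $h$.

Divide by a power of $h$ and apply a power of $\sigma$. We may then assume that
$c_i(z,0)=0$ for $i\notin[0,r]$, while $c_0(z,0)$ and $c_r(z,0)$ are nonzero. The
lowest term in $h$ of \eqref{eq.relation} gives $\sum_ic_i(z,0)=0$, so $r\ge1$.
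Let $\lambda_1,\dots,\lambda_r$ be the roots of $\sum_ic_i(z,0)\lambda^i$.

Choose a finite set $\Sigma\subset\BC^*$ containing $1$ and the nonzero roots of
$c_0(z,0)c_r(z,0)$. After enlarging $\Sigma$, there is a connected finite
unramified cover $X$ of $\BC^*\setminus\Sigma$ with two properties. The
$\lambda_j$ satisfy the assumptions of Section \ref{sub.sheets} on $X$, and the
companion matrix of $\sum_ic_i(z,0)\lambda^i$ is made upper triangular by an
invertible regular matrix $Z$ on $X$.

The terms of \eqref{eq.relation} with $i\notin[0,r]$ vanish at $h=0$, but they need
not be zero. We can remove them at the cost of passing to the ring $\calE$.

\begin{lemma}\label{lem.reduce}
We have $\sigma^rG=\sum_{i=0}^{r-1}e_i\,\sigma^iG$, where $e_i\in\calE$ and
$e_i\equiv-c_i/c_r\pmod h$.
\end{lemma}

\begin{proof}
For $j\ge r$, apply $\sigma^{j-r}$ to \eqref{eq.relation} and solve for
$\sigma^jG$. For $j<0$, apply $\sigma^j$ and solve for $\sigma^jG$. This writes
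$\sigma^jG$ as a combination of boundedly many terms $\sigma^{j'}G$, of two kinds.
In the first kind, $j'$ is nearer to $[0,r-1]$ than $j$ is. In the second,
$|j'-j|\le C$ and the coefficient is divisible by $h$.

Start from $\sigma^rG$, and repeat this substitution in every term whose exponent
lies outside $[0,r-1]$. A term reached through $k$ steps of the second kind has
taken at most $C(k+1)$ steps in all. So there are at most $C^{k+1}$ such terms,
and the process converges $h$-adically.

The coefficient of such a term is $h^k$ times a product of at most $C(k+1)$
factors. Each factor comes from a fixed finite list of functions holomorphic near
$\tX\times\{0\}$, evaluated at $(u+jh,h)$ with $|j|\le C(k+1)$. Over a compact set
$K$, the product is therefore at most $C^{k+1}$ for $|h|\le c/(k+1)$. By
\eqref{eq.norms} and \eqref{eq.cauchy},
$$
\|e_i\|_{K,R}\le\sum_{k\ge0}C^{k+1}e^{(k+1)R/c}\,\frac{R^k}{k!}<\infty. \qedhere
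$$
\end{proof}

\subsection{Resurgence}

By Lemma \ref{lem.reduce}, the vector
$Y=Z^{-1}(G,\sigma G,\dots,\sigma^{r-1}G)^T$ solves a system of the form
\eqref{eq.diff}. By (G1), \eqref{eq.cauchy} and Lemma \ref{lem.suspend}(a), it
comes from a Gevrey solution $y$ of \eqref{eq.ode}.

Fix a deck transformation $\iota$ of $\tX\to\BC^*\setminus\Sigma$ that corresponds
to a loop with winding number $1$ around $z=1$. Given $L\ge1$, choose $x_-$ with
$z(x_-)$ in the interior of the disc given by (G2) for $R=L+1$. Then
$\sum_\a\|y_\a(x_-)\|_{L+1}<\infty$. Put $x_+=\iota(x_-)$.

Add to the system one slow index $*$, with the unknown
$$
y_*(x)=\frac1{2\pi i}\int_{x_-}^x\frac{G\,dz}{z-1}.
$$
Its equation is
$$
h\pt_uy_*=\frac{h}{2\pi i}\,\frac{z}{z-1}\sum_{j,n}Z_{1j}\,y_{(j,n)} .
$$
The enlarged system still satisfies (H1) and (H2). Its solution is Gevrey, and
$y_*(x_-)=0$. The coefficients of $G$ are polynomials in $z$, so Cauchy's formula
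gives $y_*(x_+)=G(1,h)$. By Proposition \ref{prop.main}(a), this series is
$L$-continuable outside a finite set $\Omega\subset\Gamma$. Since $L$ is
arbitrary, it is resurgent.

\subsection{The singularities}

It remains to remove the dependence of $\Gamma$ on $x_-$, and so on $L$. By Lemma
\ref{lem.lattice}(e), $\Gamma=\{P(x_-):P\in\mathcal P\}$, where $\mathcal P$ is a
fixed finitely generated group of holomorphic functions on $\tX$. Let $\Gamma_f$
be its subgroup of constant functions, which is finitely generated.

Repeat the argument with a second starting point $x_-'$, obtaining a finite set
$\Omega'$. By avoiding countably many points, we can arrange that
$P(x_-')\notin\Omega$ for every nonconstant $P\in\mathcal P$. Then
$\Omega\cap\Omega'\subset\Gamma_f$.

We claim that $G(1,h)$ is $L$-continuable outside $\Omega\cap\Omega'$. Otherwise,
along some curve of length less than $L$ that avoids this set, continuation first
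fails at a positive time $\theta$. The point reached lies outside one of the two
sets, say $\Omega$. So the curve avoids $\Omega$ on some interval
$[\theta',\theta]$ with $\theta'<\theta$. Perturb the part before $\theta'$
slightly, keeping its ends, so that it too avoids $\Omega$ after time $0$. This
keeps the length below $L$ and does not change the germ at time $\theta'$. Hence
continuation up to time $\theta$ is possible, a contradiction. We may therefore
take $\Omega_L=\Omega\cap\Omega'$, which proves Theorem \ref{thm.1}. \qed

\end{document}
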